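\documentclass{amsart}
\usepackage[a4paper]{geometry}
\usepackage[parfill]{parskip}
\usepackage{amssymb}
\usepackage{enumitem}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem*{thm*}{Theorem}
\newtheorem*{cor*}{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{question}{Question}

\newcommand{\cA}{\mathcal{A}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\BN}{\mathbb{N}}
\newcommand{\BZ}{\mathbb{Z}}
\newcommand{\BQ}{\mathbb{Q}}
\newcommand{\BR}{\mathbb{R}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\ov}{\overline}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\Tor}{Tor}

\begin{document}
\title{Abelian splittings, $\Lambda$-free groups and finite presentability}
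\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
It is shown that if every finitely generated non-abelian subgroup of a finitely generated torsion-free CSA group $G$ splits over an abelian subgroup, then $G$ has a finite hierarchy over finitely generated abelian subgroups. In particular, $G$ is finitely presented, coherent and toral relatively hyperbolic. It follows that, for an arbitrary ordered abelian group $\Lambda$, every finitely generated group acting freely on a $\Lambda$-tree is finitely presented, as conjectured by Kharlampovich, Myasnikov and Serbin. It is also proved that, for every ring $R$ with torsion-free additive group, the free exponential group $F^R$ of finite rank is equationally Noetherian and limit groups over it are finitely presented.
\end{abstract}
\maketitle

\section{Introduction}

A common way to study a finitely generated group is to split it over an abelian subgroup, to split the vertex groups in turn, and to argue by induction. This requires a supply of splittings and a reason for the process to stop. The theory of actions on real trees provides the splittings in great generality, see \cite{BF95,Sela97,Gui08}. Termination is more delicate. Even a free group can be split for ever, since $\la a,b\ra$ is an HNN-extension of $\la a,b^{-1}ab\ra$. The strong accessibility theorems of Delzant and Potyagailo \cite{DP01} and of Louder and Touikan \cite{LT17} show that suitable hierarchies are finite, but they assume that the group is (almost) finitely presented. They cannot be used when finite presentability is the property to be proved.

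For limit groups the difficulty was overcome by Kharlampovich and Myasnikov \cite{KM98} and by Sela \cite{Sela01}. Every limit group embeds in Lyndon's exponential group $F^{\BZ[t]}$, see \cite{Lyn60}, which is built from the free group $F$ by extensions of centralisers. The limit group inherits a finite hierarchy and so is finitely presented. Casals-Ruiz, Duncan and Kazachkov \cite{CDK} obtained the same picture, and deduced coherence, for limit groups over coherent right-angled Artin groups. These results rely on the base group being equationally Noetherian and on its completion being fully residually the base group. For other rings of exponents the second property fails. Baumslag's free $\BQ$-group $F^{\BQ}$, see \cite{Bau60}, is not residually free, and whether $F^R$ is linear for a general ring $R$ is asked in \cite[Problem 13.39]{Kou}.

The same difficulty appears in the theory of $\Lambda$-trees. A group is \emph{$\Lambda$-free} if it acts freely and without inversions on a $\Lambda$-tree, where $\Lambda$ is an ordered abelian group. Limit groups are $\BZ^n$-free. The problem of describing all finitely generated $\Lambda$-free groups goes back to Alperin and Bass \cite{AB87,Bass91}. It was solved for $\Lambda=\BR$ by Rips, see \cite{GLP94,BF95}, and for $\Lambda=\BR^n$, ordered lexicographically, by Guirardel \cite{Gui04}, who argued by induction on $n$. For a general $\Lambda$ there is no such parameter. Kharlampovich, Myasnikov and Serbin \cite{KMS09,KMS13} proved that \emph{finitely presented} $\Lambda$-free groups are $\BR^n$-free, and conjectured that every finitely generated $\Lambda$-free group is finitely presented.

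\medskip

The aim of this paper is to show that, in all of these situations involving CSA groups, no separate reason for termination is needed. Recall that a group is \emph{CSA} if its maximal abelian subgroups are malnormal. We denote by $\cH$ the class of torsion-free CSA groups in which every finitely generated non-abelian subgroup splits over an abelian subgroup. The edge groups of these splittings are not assumed to be finitely generated.

\begin{thm*}[see Theorem \ref{thm:main} and Corollary \ref{cor:coherent}]
Every finitely generated group in $\cH$ has a finite hierarchy with finitely generated free abelian edge groups and terminal groups. In particular, it is finitely presented, coherent and toral relatively hyperbolic.
\end{thm*}

The first application is the conjecture above.

\begin{thm*}[see Theorem \ref{thm:lambda}]
Let $\Lambda$ be an ordered abelian group. Every finitely generated $\Lambda$-free group is finitely presented.
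\end{thm*}

Together with \cite{KMS09}, this shows that the finitely generated $\Lambda$-free groups are exactly the finitely generated $\BR^n$-free groups. Thus Guirardel's structure theorem \cite{Gui04} answers the Alperin--Bass problem for all $\Lambda$.

We also prove that $\cH$ is closed under ultraproducts. The Noetherian property, which is a hypothesis in the theory of limit groups, then becomes a consequence of the main theorem.

\begin{cor*}[see Theorem \ref{thm:noeth}]
Every system of equations without coefficients in finitely many variables has a finite subsystem which is equivalent to it in all groups of $\cH$ at once. Every sequence of epimorphisms between finitely generated groups of $\cH$ stabilises.
\end{cor*}

\begin{cor*}[see Theorem \ref{thm:exp}]
Let $G$ be a non-abelian finitely generated group in $\cH$, for instance a free group, and let $R$ be a ring with torsion-free additive group, for instance $\BQ$. Then the completion $G^R$ is equationally Noetherian, and every finitely generated model of its universal theory is finitely presented and coherent.
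\end{cor*}

We now describe the proof. Although $G$ is not known to be finitely presented, finitely many relations determine its first $\ell^2$-Betti number $\beta(G)$ up to an error smaller than $1$. We record such relations in a $2$-complex on the set of maximal abelian subgroups of $G$, which we call a model. Cutting the model repeatedly along splittings, we show that $G$ is a quotient of a graph of simpler groups, and that $\beta(G)$ is as large as this allows. In Section \ref{sec:glue} we show that such a quotient has no further relations. The reason is that a new relation would be a cycle through distinct cosets of the vertex groups, and distinct cosets are orthogonal in $\ell^2(G)$.

Several ideas are taken from earlier work. Tracks are due to Dunwoody \cite{Dun85}. Counting triangles, and sending a vertex to an end of a tree, come from \cite{DP01}. The argument with stable pairs and cones in Section \ref{sec:coherence} is adapted from \cite{LT17}; the difference is that our complexes are not simply connected. We use cocycles with values in affiliated operators as in Peterson and Thom \cite{PT11}, and the independence of cosets as in Linnell \cite{Lin93}. The idea that $\ell^2$-homology can bound the number of relations is inspired by Jaikin-Zapirain and Linton's proof of the coherence of one-relator groups \cite{JL25}.

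Most right-angled Artin groups are not CSA, so our results do not contain those of \cite{CDK}. We ask whether the two can be combined.

\begin{question}
Let $\mathbb G$ be a coherent right-angled Artin group. Is $\mathbb G^{\BQ}$ equationally Noetherian, and are limit groups over it finitely presented?
\end{question}

\begin{question}
Does every finitely generated torsion-free CSA group have a finite hierarchy over abelian subgroups whose terminal groups are abelian or do not split?
\end{question}

\section{Preamble}

In this section we fix notation and collect the facts that we need about CSA groups and von Neumann dimension.

\subsection{CSA groups and trees}
Let $G$ be a torsion-free CSA group and let $\cA(G)$ be the set of its maximal abelian subgroups, on which $G$ acts by conjugation. The following facts are immediate, see \cite{MR96}. The stabiliser of $A\in\cA(G)$ is $A$, and distinct elements of $\cA(G)$ intersect trivially. Hence a finite subset of $\cA(G)$ with at least two elements has trivial setwise stabiliser. If $G$ has a non-trivial abelian normal subgroup, then it is abelian. A subgroup $H\neq1$ of $G$ is again CSA, and we identify $\cA(H)$ with $\{A\in\cA(G): A\cap H\neq1\}$.

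Actions on simplicial trees are without inversions. A group \emph{splits over an abelian subgroup} if it acts on a tree with abelian, possibly trivial, edge stabilisers and without a fixed vertex. If the group is finitely generated, we may assume that there are finitely many orbits of edges.

\begin{lem}\label{lem:tree}
Let a torsion-free CSA group $G$ act on a tree with abelian edge stabilisers and finitely many orbits of edges.
\begin{enumerate}[label=(\roman*)]
\item The stabiliser of an end, or of a pair of ends, is abelian.
\item Every $A\in\cA(G)$ either fixes a vertex or acts non-trivially by translations on a line, its \emph{axis}.
\item A finitely generated non-abelian subgroup either fixes a vertex, or contains a hyperbolic element and a non-abelian free subgroup.
\end{enumerate}
\end{lem}
\begin{proof}
Let $E$ be the stabiliser of an end. Its elliptic elements form a normal subgroup $E_0$, and $E/E_0$ is cyclic. Any two elements of $E_0$ fix a common edge, so $E_0$ is abelian. Whether or not $E_0$ is trivial, it follows that $E$ is abelian. The stabiliser of a pair of ends has an abelian subgroup of index at most $2$, so it is abelian too. This proves (i), and (iii) follows from the classification of actions on trees.

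If $A$ contains a hyperbolic element, it translates the axis of that element. Suppose that all elements of $A$ are elliptic but $A$ fixes no vertex. Then $A$ fixes an end, and a non-trivial $a\in A$ fixes a ray. This ray contains distinct coherently oriented edges $e$ and $ge$, and then $g$ is hyperbolic. The stabilisers of $e$ and $ge$ both contain $a$, so both lie in $A$. By malnormality $g\in A$, a contradiction.
\end{proof}

\subsection{Affiliated operators}
Let $\cN(G)$ be the group von Neumann algebra of $G$ and $\cU(G)$ the algebra of operators affiliated to it. If $H\le G$, then $\cN(H)\subseteq\cN(G)$ and $\cU(H)\subseteq\cU(G)$. We use the following standard facts. For the first three see \cite[Chapters 6 and 8]{Luck}.
\begin{enumerate}[label=(U\arabic*)]
\item\label{U1} The ring $\cU(G)$ is the two-sided Ore localisation of $\cN(G)$ at its non-zero-divisors. If $g$ has infinite order, then $1-g$ is invertible in $\cU(G)$.
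\item\label{U2} Every left $\cU(G)$-module has a dimension in $[0,\infty]$, and $\dim\cU(G)=1$. Dimension is additive in short exact sequences and is preserved by induction from $\cU(H)$ to $\cU(G)$. The dimension of a directed union is the supremum of the dimensions. A non-zero left ideal has positive dimension.
\item\label{U3} Evaluation at the identity embeds $\cN(G)$ in $\ell^2(G)$ and maps $g\cN(H)$ into $\ell^2(gH)$. We write $\|\cdot\|$ for the resulting $\ell^2$-norm on $\cN(G)$.
\item\label{U4} If $\la a,b\ra\le G$ is non-amenable, $u\in\cU(G)$, and both $(a-1)u$ and $(b-1)u$ lie in $\cN(G)$, then $u\in\cN(G)$.
\end{enumerate}
For \ref{U4}, compare \cite{PT11}, note that $\Delta=(a-1)^*(a-1)+(b-1)^*(b-1)$ is invertible in $\cN(G)$ by Kesten's criterion, and that $\Delta u\in\cN(G)$.

For a left $\BZ G$-module $M$ we put
\[
\ov M=\cU(G)\otimes_{\BZ G}M,\qquad \rk M=\dim\ov M .
\]
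By \ref{U2}, rank is preserved by induction from a subgroup. For a $G$-set $X$, let $\BZ[X]_0$ be the kernel of the augmentation $\BZ[X]\to\BZ$.

\begin{lem}\label{lem:tor}
Let $G$ be torsion-free and let $A\le G$ be abelian. Then $\Tor_1^{\BZ G}(\cU(G),\BZ[G/A])=0$. If $A\neq1$, then also $\ov{\BZ[G/A]}=0$.
\end{lem}
\begin{proof}
The groups in question are $H_1(A;\cU(G))$ and $H_0(A;\cU(G))$. If $A=1$, the first vanishes. If $1\ne a\in A$, then $1-a$ acts on both as zero, because $a$ is central in $A$, and invertibly, by \ref{U1}.
\end{proof}

For a non-trivial torsion-free CSA group $G$ we define
\[
\beta(G)=\rk\BZ[\cA(G)]_0 .
\]
By Lemma \ref{lem:tor}, $\ov{\BZ[\cA(G)]_0}\cong H_1(G;\cU(G))$, so $\beta(G)$ is the first $\ell^2$-Betti number of $G$.

\begin{lem}\label{lem:subset}
Let $X$ be a non-empty $G$-invariant subset of $\cA(G)$. Then $\ov{\BZ[X]_0}\to\ov{\BZ[\cA(G)]_0}$ is an isomorphism. Hence $\rk\BZ[X]_0=\beta(G)$, and every $\BZ G$-homomorphism from $\BZ[X]_0$ to a $\cU(G)$-module extends uniquely to $\BZ[\cA(G)]_0$.
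\end{lem}
\begin{proof}
The quotient $\BZ[\cA(G)]_0/\BZ[X]_0$ is a direct sum of modules $\BZ[G/A]$ with $A\in\cA(G)$. Apply Lemma \ref{lem:tor}.
\end{proof}

If $G$ is finitely generated and $X$ has finitely many orbits, then $\BZ[X]_0$ is a finitely generated module. In particular $\beta(G)$ is finite.

\section{The class $\cH$}\label{sec:H}

In this section we define the class $\cH$ and the hierarchies that its members will be shown to have.

\begin{defn}
A group belongs to $\cH$ if it is torsion-free and CSA, and each of its finitely generated non-abelian subgroups splits over an abelian subgroup.
\end{defn}

Clearly $\cH$ is closed under taking subgroups.

\begin{defn}\label{defn:block}
Let $G$ be a torsion-free CSA group. A \emph{block} in $G$ is a pair $(H,\cS)$ of one of two kinds.
\begin{enumerate}[label=(\alph*)]
\item $H$ is a finitely generated non-abelian subgroup of $G$, and $\cS$ is a non-empty $H$-invariant subset of $\cA(H)$ with finitely many orbits. The \emph{weight} of the block is $\beta(H)$.
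\item $H=1$, and $\cS$ consists of two elements of $\cA(G)$. The \emph{weight} of the block is $1$.
\end{enumerate}
Given blocks $(H_1,\cS_1),\dots,(H_p,\cS_p)$, let $X=\bigcup_iG\cS_i\subseteq\cA(G)$. Their \emph{incidence graph} $\Gamma$ has vertex set $X\sqcup\bigsqcup_iG/H_i$, and has an edge from $gH_i$ to $g\cdot A$ for all $g\in G$ and $A\in\cS_i$.
\end{defn}

The group $G$ acts on the bipartite graph $\Gamma$ with finitely many orbits of edges and with abelian edge stabilisers. In both cases the weight of $(H,\cS)$ is the rank of the $\BZ H$-module $\BZ[\cS]_0$.

\begin{defn}
Finitely generated free abelian groups have \emph{level} $0$. A finitely generated torsion-free CSA group has level at most $n+1$ if it has finitely many blocks $(H_i,\cS_i)$, with each $H_i$ of level at most $n$, whose incidence graph is a tree. A group of finite level is said to have a \emph{finite hierarchy}.
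\end{defn}

\begin{lem}\label{lem:hier}
Let $G$ have a finite hierarchy. Then the following hold.
\begin{enumerate}[label=(\roman*)]
\item $G$ is finitely presented, its abelian subgroups are finitely generated, and $G\in\cH$.
\item $G$ is hyperbolic relative to a finite family of finitely generated free abelian subgroups.
\item If $G$ is non-abelian, it acts without a fixed vertex on a tree with abelian edge stabilisers, in such a way that no non-trivial element fixes a path of length $3$.
\end{enumerate}
\end{lem}
\begin{proof}
We use induction on the level, the case of level $0$ being clear. Let $\Gamma$ be the tree from the definition. Its edge stabilisers are abelian subgroups of conjugates of the $H_i$, so they are finitely generated. As $G$ is finitely generated, so are the vertex stabilisers. In particular the groups $A\in X$ are finitely generated, and $G$ is finitely presented. By Lemma \ref{lem:tree}(ii), a maximal abelian subgroup either fixes a vertex or is an extension of a subgroup of an edge group by $\BZ$, so it is finitely generated. A finitely generated non-abelian subgroup either fixes no vertex or is conjugate into some $H_i$, and in both cases it splits. This proves (i).

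For (ii), each non-trivial $H_i$ is hyperbolic relative to finitely many abelian subgroups. By \cite[Corollary 1.7]{Osin06} we may assume that these include representatives of $\cS_i$. Replace each vertex $gH_i$ of $\Gamma$ by a copy of the coned-off Cayley graph of $H_i$, or by an edge if $H_i=1$, and glue these graphs along the vertices of $X$. We obtain a tree of fine hyperbolic graphs meeting in cut vertices, which is again fine and hyperbolic. The action of $G$ on it has finitely many orbits of edges, trivial edge stabilisers and abelian vertex stabilisers. So (ii) holds by Bowditch's definition \cite{Bow12}; compare \cite{Dah03}.

For (iii), choose $\Gamma$ to realise the least possible level. If $G$ fixed a vertex, it would equal some $H_i$, which has smaller level. A path of length $3$ contains two vertices of $X$, so its stabiliser is trivial.
\end{proof}

Our induction has to carry one more property.

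\begin{defn}
A torsion-free CSA group $G$ is \emph{separated} if for all distinct $A,B\in\cA(G)$ there is a $\BZ G$-homomorphism $\varphi:\BZ[\cA(G)]_0\to\cU(G)$ with $\varphi(A-B)\neq0$. It is \emph{tame} if it is separated and has a finite hierarchy.
\end{defn}

Finitely generated free abelian groups, including the trivial group, are tame.

\section{Gluing blocks}\label{sec:glue}

We show that if $G$ is generated by tame blocks, and $\beta(G)$ is as large as possible, then there are no unexpected relations between the blocks.

\begin{prop}\label{prop:glue}
Let $G$ be a finitely generated torsion-free CSA group, and let $(H_i,\cS_i)$, $1\le i\le p$, be blocks of weights $w_i$ whose incidence graph $\Gamma$ is connected. Then $\beta(G)\le\sum_iw_i$. If equality holds and every $H_i$ is tame, then $\Gamma$ is a tree and $G$ is tame.
\end{prop}
\begin{proof}
Let
\[
W=\bigoplus_i\BZ G\otimes_{\BZ H_i}\BZ[\cS_i]_0 .
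\]
This is the module of $1$-chains of $\Gamma$ whose boundary is supported in $X$. As $\Gamma$ is connected, the boundary map $W\to\BZ[X]_0$ is onto. Since $\rk W=\sum_iw_i$, the inequality follows from Lemma \ref{lem:subset}. Assume from now on that equality holds and that the $H_i$ are tame.

Let $A'$ and $B'$ be distinct elements of $\cS_i$. There is a $\BZ H_i$-homomorphism $\psi:\BZ[\cS_i]_0\to\cU(H_i)$ with $\psi(B'-A')\neq0$. This is obvious if $H_i=1$, and otherwise it holds because $H_i$ is separated. The module $\BZ[\cS_i]_0$ is finitely generated. So, after multiplying on the right by a common denominator, we may assume that $\psi$ takes values in $\cN(H_i)$. Extend $\psi$ to a $\BZ G$-homomorphism $\hat\psi:W\to\cN(G)$ which vanishes on the other summands.

Let $c$ be an embedded cycle in $\Gamma$, or an embedded path with endpoints in $X$. Let $g_jH_i$ be the vertices of $c$ in $G/H_i$, and suppose that $c$ passes from $g_j\cdot A_j$ to $g_j\cdot B_j$ through $g_jH_i$. Then $\hat\psi(c)=\sum_jg_j\psi(B_j-A_j)$. The cosets $g_jH_i$ are distinct, so \ref{U3} gives
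\begin{equation}\label{eq:orth}
\|\hat\psi(c)\|^2=\sum_j\|\psi(B_j-A_j)\|^2 .
\end{equation}

\emph{The graph $\Gamma$ is a tree.} Suppose that $c$ is an embedded cycle. After a translation, it passes through a vertex $H_i$, between $A'$ and $B'$ say. Choose $\psi$ as above. Then $\hat\psi(c)\neq0$ by \eqref{eq:orth}. On the other hand, the image of $c$ in $\ov W$ lies in the kernel of $\ov W\to\ov{\BZ[X]_0}$, and this kernel has dimension $0$ by assumption. The map $\ov W\to\cU(G)$ induced by $\hat\psi$ sends it to a left ideal of dimension $0$, which is zero by \ref{U2}. This is a contradiction.

Thus $G$ has a finite hierarchy, and $W=\BZ[X]_0$.

\emph{The group $G$ is separated.} Let $A,B\in\cA(G)$ be distinct, choose non-trivial elements $a\in A$ and $b\in B$, and let $K=\la a,b\ra$. The group $K$ is non-abelian. We are free to conjugate the pair $(A,B)$.

Suppose that $K$ fixes a vertex of $\Gamma$. Then we may assume that $K\le H_i$, so that $A,B\in\cA(H_i)$. Choose $\varphi_i:\BZ[\cA(H_i)]_0\to\cU(H_i)$ with $\varphi_i(A-B)\neq0$. Restrict it to $\BZ[\cS_i]_0$, extend the restriction to $W$ as above, and extend the result to $\varphi:\BZ[\cA(G)]_0\to\cU(G)$ by Lemma \ref{lem:subset}. By the uniqueness in that lemma, applied to $H_i$, the map $\varphi$ agrees with $\varphi_i$ on $\BZ[\cA(H_i)]_0$. So $\varphi(A-B)\neq0$.

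Otherwise $K$ is non-amenable and contains a hyperbolic element $g$, by Lemma \ref{lem:tree}(iii). We may assume that the axis of $g$ contains consecutive vertices $A'$, $H_i$, $B'$, in the direction of translation. Choose $\psi$ as above, and let $\varphi$ be the extension of $\hat\psi$ to $\BZ[\cA(G)]_0$. The map $\delta(k)=\varphi(k\cdot A'-A')$ is a derivation from $G$ to $\cN(G)$, and by \eqref{eq:orth}
\[
\|\delta(g^n)\|^2\ge n\,\|\psi(B'-A')\|^2\qquad\text{for all }n\ge1.
\]
Suppose that $\varphi(A-B)=0$, and put $u=\varphi(A'-A)=\varphi(A'-B)$. Then $\delta(a)=(a-1)u$ and $\delta(b)=(b-1)u$. Hence $\delta(k)=(k-1)u$ for all $k\in K$, and $u\in\cN(G)$ by \ref{U4}. So $\|\delta(g^n)\|\le2\|u\|$ for all $n$, a contradiction.
\end{proof}

\begin{cor}\label{cor:onestep}
Let $K=\la H,t\ra$ be a torsion-free CSA group, where $H$ is tame and non-abelian and $t\neq1$ commutes with a non-trivial element of $H$. Then $\beta(K)\le\beta(H)$. If equality holds, then $K=H*_C\la C,t\ra$, where $C$ is the centraliser of $t$ in $H$.
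\end{cor}
\begin{proof}
Let $A\in\cA(K)$ contain $t$, and apply Proposition \ref{prop:glue} to the single block $(H,H\cdot A)$. Its incidence graph is connected because $K=\la H,A\ra$. In the case of equality we get $K=H*_CA$. As $H$ and $t$ generate $K$, we have $A=\la C,t\ra$.
\end{proof}

\section{Models}\label{sec:models}

In this section we introduce the complexes that replace a finite presentation, and we describe three ways of simplifying them. Throughout, $G$ is a finitely generated non-abelian torsion-free CSA group.

\begin{defn}
A \emph{$G$-complex} is a connected simplicial complex $Z$ of dimension at most $2$, on which $G$ acts with abelian vertex stabilisers and finitely many orbits of simplices. A vertex is \emph{free} if its stabiliser is trivial. Let $t(Z)$ be the number of orbits of triangles and $v(Z)$ the number of orbits of free vertices. Using oriented chains, put
\[
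M(Z)=C_1(Z)/\partial C_2(Z),\qquad h(Z)=\rk M(Z)-v(Z).
\]
A \emph{model} of $G$ is a $G$-complex whose vertex set is a $G$-invariant subset of $\cA(G)$.
\end{defn}

A model has no free vertices, and $G$ acts freely on its edges and triangles. We stress that a model need not be simply connected.

\begin{lem}\label{lem:exist}
For every $\varepsilon>0$ there is a model $Y$ with $h(Y)<\beta(G)+\varepsilon$.
\end{lem}
\begin{proof}
Fix $A\in\cA(G)$ and a finite generating set $S$ of $G$. Let $Y_0$ be the connected graph on $X=G\cdot A$ whose edges are the translates of $\{A,s\cdot A\}$, for $s\in S\setminus A$. Given finitely many closed edge paths $A_0,A_1,\dots,A_r=A_0$ in $Y_0$, let $Y$ be obtained by adding the orbits of all the simplices $\{A_0,A_{i-1},A_i\}$. Then $C_1(Y_0)\to M(Y)$ is onto and kills the given paths.

The kernel of $\ov{C_1(Y_0)}\to\ov{\BZ[X]_0}$ is the directed union of the submodules generated by finitely many closed paths. By \ref{U2} and Lemma \ref{lem:subset}, a suitable choice of paths gives $h(Y)<\beta(G)+\varepsilon$.
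\end{proof}

\begin{lem}\label{lem:collapse}
For every $G$-complex $Z$ there are a model $Y$ and an equivariant simplicial map from $Z$ onto $Y$ such that $h(Y)\le h(Z)$ and $t(Y)\le t(Z)$. If some triangle of $Z$ has a free vertex, we can arrange that $t(Y)<t(Z)$.
\end{lem}
\begin{proof}
An equivariant map defined on the vertices of $Z$ determines a complex $Z'$, whose simplices are the images of those of $Z$. We have $t(Z')\le t(Z)$, and $M(Z')$ is a quotient of $M(Z)$.

Let $x$ be a free vertex and $y=\{x,x'\}$ an edge. If $x'\notin Gx$, map $gx$ to $gx'$ for all $g$. If $x'=g_0x$, map the orbit $Gx$ onto $G/\la g_0\ra$. Leave the other vertices unchanged. In both cases $Z'$ is a $G$-complex with $v(Z')=v(Z)-1$, and $y$ is collapsed. The class of $y$ generates a submodule of dimension $1$ in $\ov{M(Z)}$. Indeed, the component of $\partial y$ in $\ov{\BZ[Gx]}\cong\cU(G)$ is $\pm1$ or $\pm(g_0-1)$, which is invertible. Hence $\rk M(Z')\le\rk M(Z)-1$ and $h(Z')\le h(Z)$. If $y$ lies in a triangle, then $t(Z')<t(Z)$.

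Repeat this until there are no free vertices. Then map each vertex to the maximal abelian subgroup containing its stabiliser.
\end{proof}

\subsection{Reduced models}
A model $Y$ is \emph{reduced} if there is no model $Y'$ of $G$ with $h(Y')\le h(Y)$ and $t(Y')<t(Y)$. Consider the equivalence relation on the triangles of $Y$ generated by having a common edge. The union of the triangles in one class is a \emph{piece} of $Y$. We call $Y$ \emph{solid} if it is equal to a single piece.

\begin{lem}\label{lem:pieces}
Let $Y$ be a reduced model. Let $P_1,\dots,P_p$ represent the orbits of pieces, let $H_i$ be the stabiliser of $P_i$, and let $y_1,\dots,y_k$ represent the orbits of edges which lie in no triangle. Then $H_i$ is finitely generated and non-abelian, $P_i$ is a solid model of $H_i$, and
\[
t(Y)=\sum_it(P_i),\qquad h(Y)=\sum_ih(P_i)+k .
\]
The pairs $(H_i,P_i^{(0)})$ and $(1,y_j)$ are blocks, and their incidence graph is connected.
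\end{lem}
\begin{proof}
Let $P$ be a piece with stabiliser $H$. An element of $G$ which maps an edge of $P$ into $P$ belongs to $H$. So $H$ acts freely, with finitely many orbits, on the connected graph of incidences between the edges and triangles of $P$. Therefore $H$ is finitely generated.

Suppose that $A\cap H=1$ for some vertex $A$ of $P$. For every pair $(P',A')$ in the orbit of $(P,A)$, introduce a new vertex, use it instead of $A'$ in the simplices of $P'$, and join it to $A'$ by a new edge. We obtain a $G$-complex $Z$ with $t(Z)=t(Y)$, $v(Z)=1$ and $M(Z)=M(Y)\oplus\BZ G$. Thus $h(Z)=h(Y)$, and some triangle of $Z$ has a free vertex. By Lemma \ref{lem:collapse}, this contradicts the assumption that $Y$ is reduced.

So all vertices of $P$ lie in $\cA(H)$. As there are at least three of them, $H$ is non-abelian. Finally,
\[
M(Y)=\bigoplus_i\BZ G\otimes_{\BZ H_i}M(P_i)\ \oplus\ (\BZ G)^k,
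\]
and the incidence graph is connected because $Y$ is.
\end{proof}

The link of a vertex $A$ of $Y$ is the graph whose vertices are the edges of $Y$ at $A$ and whose edges are the triangles at $A$. The set of triangles forming an embedded cycle in some link is called a \emph{cone}.

\begin{lem}\label{lem:cones}
Let $Y$ be a solid reduced model. Then the equivalence relation on triangles generated by lying in a common cone has a single class.
\end{lem}
\begin{proof}
For an edge $y$ of $Y$, let $n_y$ be the number of classes containing a triangle with side $y$. Let $e$ be the number of orbits of edges, and put $d=\sum(n_y-1)$, the sum being over orbits of edges. Since $Y$ is solid, it suffices to show that $d=0$.

Take the disjoint union of the triangles of $Y$, and glue two of them along a side whenever they share that side in $Y$ and lie in the same class. Make no other identifications. The result is a simplicial complex $Z_0$ with one component for each class. An edge $y$ of $Y$ has $n_y$ copies in $Z_0$. A vertex of $Z_0$ over $A$ corresponds to a component of the subgraph of the link of $A$ formed by the triangles of one class.

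Choose equivariantly an endpoint of each edge $y$ of $Y$, and join the corresponding endpoints of the $n_y$ copies of $y$ by $n_y-1$ new edges. This is possible since $G$ acts freely on edges, and it gives a $G$-complex $Z$ with $t(Z)=t(Y)$. The module $M(Y)$ is obtained from $M(Z_0)$ by imposing $d$ relations, and $M(Z)$ is obtained from it by adding $d$ generators. Hence
\begin{equation}\label{eq:unzip}
\rk M(Z)\le h(Y)+2d .
\end{equation}

Define a bipartite graph $\Phi$ as follows. Its nodes are the vertices of $Z_0$ and the oriented edges of $Y$. Each oriented edge of $Z_0$ gives an edge of $\Phi$, joining its initial vertex to its image in $Y$. Every component of $\Phi$ lies over one vertex of $Y$, so has abelian stabiliser.

We claim that $\Phi$ is a forest. An embedded cycle of $\Phi$ over $A$ passes through at least two vertices of $Z_0$. These correspond to connected subgraphs $L_1,\dots,L_r$ of the link of $A$, no two of which share an edge. The cycle gives a $1$-cycle $c_1+\dots+c_r$ in the link, with $c_j$ supported in $L_j$ and $\partial c_1\neq0$. This $1$-cycle is a sum of embedded cycles. Each of them is a cone, so it either lies in $L_1$ or shares no edge with $L_1$. Hence $\partial c_1=0$, which proves the claim.

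By Lemma \ref{lem:tor}, applied to the stabilisers of the components, $\ov{C_1(\Phi)}\to\ov{C_0(\Phi)}$ is injective. The graph $\Phi$ has $2(e+d)$ orbits of edges, all free, and $2e+v(Z)$ free orbits of nodes. Comparing dimensions gives $v(Z)\ge2d$. So $h(Z)\le h(Y)$ by \eqref{eq:unzip}. If $d>0$, then $Z$ has a free vertex, and every vertex of $Z$ lies in a triangle. Lemma \ref{lem:collapse} then shows that $Y$ is not reduced.
\end{proof}

\subsection{Cutting a model along a splitting}\label{sec:cut}
Let $Y$ be a model, and let $G$ act on a tree $T$ with abelian edge stabilisers and finitely many orbits of edges. Using Lemma \ref{lem:tree}(ii), we choose equivariantly a point $f(A)$ for each vertex $A$ of $Y$. If $A$ fixes a vertex of $T$, we let $f(A)$ be such a vertex. Otherwise we let $f(A)$ be an end of the axis of $A$, and we call $A$ \emph{ideal}. By Lemma \ref{lem:tree}(i), distinct ideal vertices are sent to distinct ends. So an edge $y=\{A,B\}$ of $Y$ determines a geodesic $\gamma_y$ from $f(A)$ to $f(B)$, possibly a single vertex. A triangle $\{A,B,C\}$ determines a vertex of $T$, the \emph{median} of $f(A)$, $f(B)$ and $f(C)$.

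Consider the pairs $(y,e)$, where $y$ is an edge of $Y$ and $e$ is an edge of $\gamma_y$. A \emph{track} is a class $[y,e]$ of the equivalence relation on these pairs generated by the following rule. We set $(y,e)\sim(y',e)$ if
\begin{enumerate}[label=(\alph*)]
\item $y$ and $y'$ are sides of a triangle, or
\item $y$ and $y'$ have a common ideal vertex whose axis contains $e$.
\end{enumerate}

We define a complex $Y^\sharp$. Its vertices are the tracks and the non-ideal vertices of $Y$. For an edge $y=\{A,B\}$, list $A$ if it is not ideal, then the tracks $[y,e]$ in their order along $\gamma_y$, and then $B$ if it is not ideal. Join consecutive terms by edges. We call the resulting path, which may be infinite, the \emph{line} of $y$. It has exactly one edge \emph{over} each vertex of $\gamma_y$.

Let $\{A,B,C\}$ be a triangle with median $m$. Put $z_A=A$ if $f(A)=m$. Otherwise put
\[
z_A=[\{A,B\},e]=[\{A,C\},e],
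\]
where $e$ is the first edge from $m$ towards $f(A)$. Define $z_B$ and $z_C$ in the same way. These three vertices are distinct, and they are joined in pairs by the edges over $m$ of the lines of the three sides. We fill in the \emph{central triangle} $\{z_A,z_B,z_C\}$. This completes the definition of $Y^\sharp$.

\begin{lem}\label{lem:cut}
The complex $Y^\sharp$ is a $G$-complex, $t(Y^\sharp)\le t(Y)$ and $h(Y^\sharp)\le h(Y)$.
\end{lem}
\begin{proof}
The stabiliser of a track $[y,e]$ fixes $e$, so it is abelian. Let $A$ be ideal. Every edge $e$ of its axis lies in $\gamma_y$ for some edge $y$ at $A$, and by (b) the track $[y,e]$ does not depend on $y$. These tracks form a line $\ell_A$ in $Y^\sharp$, on which $A$ acts with finitely many orbits. All but finitely many edges of the line of $y$ lie on the lines $\ell_A$ of its ideal endpoints. So $Y^\sharp$ has finitely many orbits of simplices. The lines of two edges with a common vertex meet, so $Y^\sharp$ is connected. Clearly $t(Y^\sharp)\le t(Y)$.

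Let $Y^+$ be obtained from $Y^\sharp$ by attaching, for each ideal $A$, the simplicial cone over $\ell_A$ with apex $A$. By Lemma \ref{lem:tor}, the boundary map
\[
\BZ G\otimes_{\BZ A}C_1(\ell_A)\longrightarrow\BZ G\otimes_{\BZ A}C_0(\ell_A)
\]
becomes an isomorphism after tensoring with $\cU(G)$. These modules are spanned by the new triangles and the new edges, respectively. Hence $\ov{M(Y^\sharp)}\to\ov{M(Y^+)}$ is an isomorphism.

For an edge $y=\{A,B\}$ and a vertex $z$ on its line, let $p_y(A,z)\in M(Y^+)$ be the class of the path from $A$ to $z$ along the line of $y$. If $A$ is ideal, this path starts with an edge from $A$ to a vertex far out on $\ell_A$; its class does not depend on which vertex is used. Put
\[
\sigma(A,B)=p_y(A,z)-p_y(B,z),
\]
which does not depend on $z$. In a triangle $\{A,B,C\}$, the lines of the two sides at $A$ agree up to $z_A$. So $\sigma(A,B)+\sigma(B,C)+\sigma(C,A)$ is the class of the boundary of the central triangle, which is zero. Thus $\sigma$ defines a homomorphism $M(Y)\to M(Y^+)$. Let $Q$ be the cokernel of $\ov{M(Y)}\to\ov{M(Y^+)}$.

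In $Q$ the elements $p_y(A,z)$ and $p_y(B,z)$ are equal. If $z$ is a vertex of $Y$, they are zero. If $z$ is a track, their common value is unchanged by the moves (a) and (b), as one sees by measuring from the common vertex of $y$ and $y'$. So this value depends only on $z$, and we denote it by $q(z)$. The map $q$ is equivariant. If $g\neq1$ fixes $z$, then $(1-g)q(z)=0$, so $q(z)=0$. An oriented edge $(z,z')$ of $Y^\sharp$ has class $q(z')-q(z)$ in $Q$, and these classes generate $Q$. Hence $Q$ is generated by $v(Y^\sharp)$ elements, and $\rk M(Y^\sharp)\le h(Y)+v(Y^\sharp)$.
\end{proof}

\section{Coherence of groups in $\cH$}\label{sec:coherence}

We can now prove the main theorem. Since we do not yet know that $\beta(G)$ is an integer, the inductive statement takes the following form.

\begin{prop}\label{prop:main}
Let $G\in\cH$ be finitely generated and non-abelian, and let $Y$ be a model of $G$. Then there is an integer $n$ with $\beta(G)\le n\le h(Y)$, such that either $\beta(G)<n$ or $G$ is tame.
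\end{prop}
\begin{proof}
Suppose that there is a counterexample $(G,Y)$. Let $t$ be the least value of $t(Y)$ over all counterexamples, and call a counterexample \emph{minimal} if $t(Y)=t$. If $(G,Y)$ is a counterexample and $Y'$ is a model of $G$ with $h(Y')\le h(Y)$, then $(G,Y')$ is also a counterexample. So the model in a minimal counterexample is reduced.

\smallskip
\textbf{Step 1.} \emph{A minimal counterexample has exactly one orbit of pieces, and each piece is a solid minimal counterexample.}

We use the notation of Lemma \ref{lem:pieces}. Suppose that no $(H_i,P_i)$ is a counterexample. Let $n_i$ be the corresponding integers and put $n=\sum_in_i+k$. By Proposition \ref{prop:glue} and Lemma \ref{lem:pieces},
\[
\beta(G)\le\sum_i\beta(H_i)+k\le n\le h(Y).
\]
If $\beta(G)=n$, then $\beta(H_i)=n_i$ for all $i$. So the $H_i$ are tame, and $G$ is tame by Proposition \ref{prop:glue}. This contradicts the choice of $(G,Y)$. Hence some $(H_i,P_i)$ is a counterexample. By minimality $t(P_i)=t$, so there is no other orbit of pieces.

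\smallskip
\textbf{Step 2.} \emph{An infinite sequence of counterexamples.}

Let $(G_0,Y_0)$ be a solid minimal counterexample. Suppose that a solid minimal counterexample $(G_k,Y_k)$ has been defined. As $G_k\in\cH$, it acts without a fixed vertex on a tree $T_k$, with abelian edge stabilisers and finitely many orbits of edges. Form $Y_k^\sharp$ as in Section \ref{sec:cut}, and map it onto a model $Y'_k$ of $G_k$ by Lemma \ref{lem:collapse}. By Lemmas \ref{lem:collapse} and \ref{lem:cut}, $(G_k,Y_k')$ is a minimal counterexample. Let $Y_{k+1}$ be a piece of $Y'_k$ and let $G_{k+1}$ be its stabiliser. By Step 1, $(G_{k+1},Y_{k+1})$ is a solid minimal counterexample.

Every triangle of $Y_k'$ is the image of the central triangle of a triangle of $Y_k$. The triangles of $Y_k$ and those of $Y'_k$ both form free $G_k$-sets with $t$ orbits. So this correspondence is an equivariant bijection, and it matches the vertices of corresponding triangles.

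Let $\hat Y_k=G_0\times_{G_k}Y_k$, a disjoint union of copies of $Y_k$. By Step 1, the bijections above identify the triangles of $\hat Y_k$ with those of $\hat Y_{k+1}$, equivariantly and respecting vertices. We may therefore regard all the $\hat Y_k$ as being glued from one $G_0$-set of triangles. These triangles have $6t$ orbits of oriented sides. For oriented sides $s$ and $s'$, write $s\sim_ks'$ if they give the same oriented edge of $\hat Y_k$.

Since $G_0$ acts freely on the oriented edges of $\hat Y_k$, a class of $\sim_k$ meets each orbit of oriented sides at most once. So there are at most $(6t)^2$ orbits of pairs $(s,s')$ with $s\sim_ks'$. Let
\[
R_k=\{(s,s'): s\sim_js'\text{ for all }j\ge k\}.
\]
The sets $R_k$ are $G_0$-invariant and increasing, and each has at most $(6t)^2$ orbits. Hence there is $N$ such that $R_k=R_N$ for all $k\ge N$.

\smallskip
\textbf{Step 3.} \emph{Fans persist.}

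An \emph{angle} is an ordered pair $(s^-,s^+)$ of distinct oriented sides of a triangle with the same initial vertex. A \emph{$k$-fan} is a non-empty finite cyclic sequence of angles $(s_i^-,s_i^+)$ such that $s_i^+\sim_ks_{i+1}^-$ for all $i$.

Consider a $k$-fan. After a translation it lies in $Y_k$, and all its angles are at one vertex $A$. Let $y_i$ be the edge given by $s_i^+$ and $s_{i+1}^-$, and let $m_i\in T_k$ be the median of the $i$-th triangle. Order the vertices of $T_k$ by setting $m\le m'$ if $m$ lies on the geodesic from $f(A)$ to $m'$. Both $m_i$ and $m_{i+1}$ lie on $\gamma_{y_i}$, so they are comparable. The predecessors of any vertex are linearly ordered. It follows that the set of the $m_i$ has a least element $m$. We claim that the angles with $m_i=m$ form a $(k+1)$-fan, which we call the \emph{derived} fan.

Let $i<j$ be consecutive indices, read cyclically, with $m_i=m_j=m$. In the central triangles, $s_i^+$ is the edge over $m$ of the line of $y_i$, and $s_j^-$ is the edge over $m$ of the line of $y_{j-1}$. Both are oriented away from $A$. If $i<l<j$, then $m<m_l$. So the lines of $y_{l-1}$ and $y_l$ agree up to and including their edge over $m$, by rule (a). Thus $s_i^+$ and $s_j^-$ give the same oriented edge of $Y_k^\sharp$, and hence of $Y'_k$. This means that $s_i^+\sim_{k+1}s_j^-$, as claimed.

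\smallskip
\textbf{Step 4.} \emph{Conclusion.}

A cone of $Y_N$ gives an $N$-fan whose edges $y_i$ are distinct. Its successive derived fans form a decreasing sequence of non-empty subsequences, which is eventually constant. Let $i<j$ be consecutive indices in the final subsequence. Then $(s_i^+,s_j^-)\in R_k=R_N$ for some $k\ge N$. So $s_i^+\sim_Ns_j^-$, that is, $y_i=y_{j-1}$. As the $y_i$ are distinct, $j=i+1$. Thus no angle was ever discarded. In particular, all the triangles of the cone have the same median in $T_N$.

By Lemma \ref{lem:cones}, all the triangles of $Y_N$ have the same median. This vertex of $T_N$ is fixed by $G_N$, a contradiction.
\end{proof}

\begin{thm}\label{thm:main}
Let $G\in\cH$ be finitely generated and non-trivial. Then $G$ is tame and $\beta(G)$ is an integer. In particular, a finitely generated torsion-free CSA group belongs to $\cH$ if and only if it has a finite hierarchy.
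\end{thm}
\begin{proof}
If $G$ is abelian, it is tame and $\beta(G)=0$. Otherwise, by Lemma \ref{lem:exist}, there is a model $Y$ with $h(Y)<\lfloor\beta(G)\rfloor+1$. The integer $n$ of Proposition \ref{prop:main} satisfies $\beta(G)\le n\le\lfloor\beta(G)\rfloor$. So $\beta(G)=n$ and $G$ is tame. The converse is part of Lemma \ref{lem:hier}(i).
\end{proof}

Since $\cH$ is closed under subgroups, Lemma \ref{lem:hier} gives the following.

\begin{cor}\label{cor:coherent}
Groups in $\cH$ are coherent. Finitely generated groups in $\cH$ are finitely presented and toral relatively hyperbolic.
\end{cor}

\begin{rem}
The CSA hypothesis cannot be omitted. The group $\BZ\wr\BZ$ is torsion-free and not finitely presented. Each of its non-abelian subgroups maps onto $\BZ$ with abelian kernel, and so splits over an abelian subgroup.
\end{rem}

\section{Finitely generated $\Lambda$-free groups are finitely presented}\label{sec:lambda}

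In this section we show that $\Lambda$-free groups belong to $\cH$. The argument is standard, compare \cite{Gui04,Sela97}, and we give it in a form that also serves in the next section. We refer to \cite{Chi01} for $\Lambda$-trees. For an isometry $g$ which is not an inversion, $\ell(g)$ is its translation length and $C_g$ is its axis or fixed set.

\begin{lem}\label{lem:helly}
Let a group with finite generating set $S$ act without inversions on a $\Lambda$-tree. Let $\lambda$ be the largest of the lengths $\ell(s)$ and $\ell(ss')$, for $s,s'\in S$. Then there is a point $x$ with $d(x,sx)\le3\lambda$ for all $s\in S$.
\end{lem}
\begin{proof}
If $C_s$ and $C_{s'}$ are disjoint, then $\ell(ss')=\ell(s)+\ell(s')+2d(C_s,C_{s'})$. So the closed $\lambda$-neighbourhoods of the sets $C_s$ are subtrees which meet in pairs. Hence they have a common point $x$, and $d(x,sx)=\ell(s)+2d(x,C_s)\le3\lambda$.
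\end{proof}

We use the following case of \cite[Main Theorem]{Gui08}. An arc is \emph{stable} if all its subarcs have the same pointwise stabiliser.

\begin{thm}[Guirardel]\label{thm:gui}
Let a finitely generated group $G$ act minimally and non-trivially on an $\BR$-tree. Suppose that tripod stabilisers are trivial and that every arc with non-trivial stabiliser is stable. Then either $G$ splits over the trivial group, or the tree is a graph of actions in which each vertex action is simplicial, of Seifert type or axial.
\end{thm}

\begin{prop}\label{prop:split}
Let $G$ be a finitely generated non-abelian torsion-free CSA group acting without inversions on a $\Lambda$-tree $T$. Suppose that there is $\kappa\ge0$ in $\Lambda$ such that
\begin{enumerate}[label=(\roman*)]
\item no non-trivial element of $G$ fixes a segment of length greater than $\kappa$, and
\item some $g_0\in G$ satisfies $\ell(g_0)>n\kappa$ for all $n\in\BN$.
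\end{enumerate}
Then $G$ splits over an abelian subgroup.
\end{prop}
\begin{proof}
Extending scalars, we may assume that $\Lambda$ is divisible. Take $\lambda$ and $x$ as in Lemma \ref{lem:helly}. Let $\Lambda_1$ be the convex subgroup generated by $\lambda$. It contains $\ell(g_0)$, so $\lambda>n\kappa$ for all $n$. Let $\Lambda_0$ be the largest convex subgroup not containing $\lambda$. Then $\kappa\in\Lambda_0$, and $\Lambda_1/\Lambda_0$ is a dense subgroup of $\BR$.

The points whose distance from $x$ lies in $\Lambda_1$ form an invariant subtree of $T$. In this subtree, identify points whose distance lies in $\Lambda_0$, and extend scalars to $\BR$. We obtain an action of $G$ on an $\BR$-tree $\hat T$. It is non-trivial, because some element has translation length $\lambda$ in $T$.

Suppose that $g\neq1$ fixes an arc of $\hat T$. If the image of $z\in T$ is fixed by $g$, then $\ell(g)$ and $d(z,C_g)$ lie in $\Lambda_0$. So $C_g$ contains a segment whose length is not in $\Lambda_0$, and $g$ is hyperbolic in $T$ by (i). Moreover, the fixed set of $g$ in $\hat T$ is the closure of the image of its axis. In particular it contains no tripod.

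Suppose that $h\neq1$ fixes a subarc. Then the axes of $g$ and $h$ share a segment whose length is not in $\Lambda_0$, and both translate it by elements of $\Lambda_0$. So $[g,h]$ fixes a segment of length greater than $\kappa$, and is trivial. Commuting hyperbolic elements have the same axis, so $g$ and $h$ have the same fixed set in $\hat T$. Thus arc stabilisers are abelian, and Theorem \ref{thm:gui} applies to the minimal subtree of $\hat T$.

If $G$ splits over the trivial group, we are done. Otherwise consider a vertex action whose tree is not a point. If it is simplicial, $G$ splits over an arc stabiliser. If it is of Seifert type, its kernel fixes a tripod and is trivial. The vertex group is then the fundamental group of a surface carrying an arational foliation, and $G$ splits over the cyclic group of an essential two-sided simple closed curve. If it is axial, the vertex group acts on a line with abelian kernel, so it is abelian, being torsion-free and CSA. It is therefore a proper subgroup of $G$, and $G$ splits over an incident edge group.
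\end{proof}

\begin{thm}\label{thm:lambda}
For every ordered abelian group $\Lambda$, every $\Lambda$-free group belongs to $\cH$. In particular, finitely generated $\Lambda$-free groups are finitely presented, coherent and toral relatively hyperbolic.
\end{thm}
\begin{proof}
A $\Lambda$-free group is torsion-free and CSA, see \cite{Bass91} or \cite[Chapter 5]{Chi01}. Proposition \ref{prop:split}, with $\kappa=0$, applies to each of its finitely generated non-abelian subgroups. Now use Corollary \ref{cor:coherent}.
\end{proof}

It is proved in \cite{KMS09}, see also \cite{KMS13}, that a finitely presented $\Lambda$-free group is $\BR^n$-free for some $n$. Hence we obtain the following.

\begin{cor}
A finitely generated group is $\Lambda$-free for some $\Lambda$ if and only if it is $\BR^n$-free for some $n$.
\end{cor}

\section{Ultraproducts and equations}

We show that $\cH$ is preserved by ultraproducts. It follows that $\cH$ is an equationally Noetherian family in the sense of Groves and Hull \cite{GH19}. All ultrafilters below are non-principal.

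\begin{prop}\label{prop:ultra}
An ultraproduct of groups in $\cH$ belongs to $\cH$.
\end{prop}
\begin{proof}
Being torsion-free and CSA is expressed by universal sentences, so it passes to ultraproducts. Let $L$ be a non-abelian subgroup of the ultraproduct with finite generating set $S$. Choose representatives for the elements of $S$, and let $L_i$ be the subgroup generated by their $i$-th coordinates. Almost every $L_i$ is non-abelian. By Theorem \ref{thm:main}, it acts on a tree $T_i$ as in Lemma \ref{lem:hier}(iii).

The group $L$ acts without inversions on the ultraproduct of the $T_i$, which is a tree over an ultrapower of $\BZ$. Segments of length $1$ have abelian stabilisers, and no non-trivial element fixes a segment of length greater than $2$. By Serre's lemma, for almost every $i$ one of the finitely many elements $s$ and $ss'$, with $s,s'\in S$, is hyperbolic in $T_i$. So $L$ contains a hyperbolic element.

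If some element of $L$ has infinite translation length, apply Proposition \ref{prop:split} with $\kappa=2$. Otherwise, by Lemma \ref{lem:helly}, there is a point which every element of $L$ moves a finite distance. The points at finite distance from it form an invariant simplicial tree, and this gives the required splitting.
\end{proof}

A group is \emph{equationally Noetherian} if every system of equations in finitely many variables, with coefficients in the group, is equivalent to a finite subsystem, see \cite{BMR99}.

\begin{thm}\label{thm:noeth}
Let $\Sigma$ be a subset of a free group of finite rank. There is a finite subset $\Sigma_0\subseteq\Sigma$ such that, in every group of $\cH$, every solution of $\Sigma_0=1$ is a solution of $\Sigma=1$. In particular, finitely generated groups in $\cH$ are equationally Noetherian, and every sequence of epimorphisms between such groups stabilises.
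\end{thm}
\begin{proof}
Enumerate $\Sigma$. If there is no such $\Sigma_0$, then for each $k$ there is a tuple $p_k$, in a group of $\cH$, which solves the first $k$ equations but not all of $\Sigma$. In an ultraproduct, the tuple $p=(p_k)$ solves $\Sigma$. By Proposition \ref{prop:ultra} and Corollary \ref{cor:coherent}, the group $\la p\ra$ is finitely presented. Its defining relations hold for almost every $p_k$, and they imply $\Sigma$. This is a contradiction.

For equations with coefficients in a finitely generated group, treat the generators as further variables. For a sequence of epimorphisms, take $\Sigma$ to be the union of the kernels in a common free group.
\end{proof}

\section{Exponential groups}

Let $R$ be an associative ring with identity whose additive group is torsion-free, and let $G$ be a non-abelian torsion-free CSA group. We refer to \cite{MR96,CDK} for the definition of the $R$-completion $G^R$. We need the following facts from \cite{MR96}.
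\begin{itemize}
\item The group $G^R$ is torsion-free and CSA, and contains $G$.
\item It is generated from $G$ by the group operations and the maps $g\mapsto g^r$, $r\in R$, and $g^r$ commutes with $g$.
\item It is the union of a chain $G=G^{(0)}\le G^{(1)}\le\cdots$, in which $G^{(n+1)}$ is the fundamental group of a tree of groups with one vertex group $G^{(n)}$ and all other vertex groups abelian.
\end{itemize}

\begin{thm}\label{thm:exp}
Let $G\in\cH$ be finitely generated and non-abelian, and let $R$ be as above.
\begin{enumerate}[label=(\roman*)]
\item Every finitely generated model of the universal theory of $G^R$, in particular every finitely generated fully residually $G^R$ group, has a finite hierarchy. So it is finitely presented and coherent.
\item The group $G^R$ is equationally Noetherian.
\end{enumerate}
\end{thm}
\begin{proof}
Let $K\le G^R$ be finitely generated and non-abelian, and let $n$ be least such that a conjugate of $K$ lies in $G^{(n)}$. If $n=0$, then $K$ splits because $G\in\cH$. Otherwise this conjugate fixes no vertex of the Bass--Serre tree of $G^{(n)}$, so again $K$ splits over an abelian subgroup. Thus $G^R\in\cH$. A finitely generated model of the universal theory of $G^R$ embeds in an ultrapower of $G^R$. So (i) follows from Proposition \ref{prop:ultra} and Theorem \ref{thm:main}.

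Part (ii) does not follow directly from Theorem \ref{thm:noeth}, since the coefficients of a system need not lie in a finitely generated subgroup. Suppose that it fails. Then there are equations $s_1,s_2,\dots$ over $G^R$ in finitely many variables, and tuples $p_k$, such that $p_k$ solves $s_1,\dots,s_k$ but not $s_{k+1}$. Choose a chain $G=G_0\le G_1\le\cdots$ of subgroups of $G^R$ whose union contains all the coefficients and all the coordinates of the $p_k$. We may assume that $G_{j+1}=\la G_j,t_j\ra$, where $t_j\neq1$ commutes with a non-trivial element of $G_j$.

In an ultrapower of $G^R$, the tuple $p=(p_k)$ solves every $s_i$. Put $L_j=\la G_j,p\ra$. All the groups $G_j$ and $L_j$ lie in $\cH$, so they are tame. As $L_j$ is finitely presented, for almost every $k$ there is a homomorphism
\[
\pi_{j,k}:L_j\to G^R
\]
which is the identity on $G_j$ and maps $p$ to $p_k$.

By Theorem \ref{thm:main} and Corollary \ref{cor:onestep}, $\beta(G_j)$ and $\beta(L_j)$ are non-increasing sequences of non-negative integers. Discarding finitely many terms, we may assume that both are constant. Corollary \ref{cor:onestep} then gives
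\[
G_{j+1}=G_j*_{D_j}\la D_j,t_j\ra,\qquad L_{j+1}=L_j*_{C_j}\la C_j,t_j\ra,
\]
where $1\neq D_j\le C_j$ are the centralisers of $t_j$ in $G_j$ and $L_j$.

It follows that $H_1(G_j;\BQ)\to H_1(G_{j+1};\BQ)$ is injective. Its cokernel has dimension $0$ if a positive power of $t_j$ lies in $D_j$, and dimension $1$ otherwise. The same holds for $L_j$ and $C_j$. So the difference of Betti numbers $b_1(L_j)-b_1(G_j)$ is non-increasing, and it drops exactly when a positive power of $t_j$ lies in $C_j$ but none lies in $D_j$. This difference is non-negative. Indeed, the image of $\pi_{j,k}$ lies in some $G_{j'}$, and so $H_1(G_j;\BQ)\to H_1(L_j;\BQ)$ is injective. Discarding finitely many more terms, we may assume that it never drops.

We claim that a homomorphism $\pi:L_j\to G^R$ which is the identity on $G_j$ extends to $L_{j+1}$ by $t_j\mapsto t_j$. The abelian group $\pi(C_j)$ contains $D_j\neq1$, so it lies in the centraliser $B$ of $t_j$ in $G^R$, which is torsion-free abelian. If no positive power of $t_j$ lies in $C_j$, then $\la C_j,t_j\ra=C_j\times\la t_j\ra$ and the claim is clear. Otherwise $t_j^m\in D_j$ for some $m\ge1$. Then $\pi|_{C_j}$ extends uniquely to a homomorphism $\la C_j,t_j\ra\to B\otimes\BQ$. This extension fixes $t_j^m$, hence fixes $t_j$, and so takes values in $B$. The claim follows from the amalgam decomposition of $L_{j+1}$.

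Now choose $j$ and $k$ for which $\pi_{j,k}$ exists. By the claim, it extends to the union of the $L_i$, fixing all the coefficients. Since $p$ solves $s_{k+1}$, so does $p_k$. This is a contradiction.
\end{proof}

\begin{cor}
Let $F$ be a non-abelian free group of finite rank. The free $\BQ$-group $F^{\BQ}$ is equationally Noetherian, and limit groups over it are finitely presented.
\end{cor}

\end{document}
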